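\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem*{terminology}{Terminology}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbf A}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\E}{\mathbb E}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\inv}{inv}

\begin{document}

\title{Strong approximation for fibrations with two non-split fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove strong approximation for the difference of two arbitrary norm forms over a number field. From it we deduce the fibration method for strong approximation over the affine line with two non-split rational fibers. The result is unconditional and allows arbitrary splitting fields and Brauer--Manin obstructions in the fibers.
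\end{abstract}

\maketitle

\section{Introduction}

Our subject is the following form of the fibration problem for integral points.

\begin{question}\label{question}
Let $X$ be a smooth variety over a number field $k$, let $v_0$ be an archimedean place, and let $f:X\to\mathbb A^1_k$ be a morphism with geometrically integral generic fiber. Suppose that the smooth fibers above rational points satisfy strong approximation with Brauer--Manin obstruction off $v_0$. When does $X$ inherit this property?
\end{question}

For rational points on proper fibrations over $\mathbb P^1_k$, the method goes back to Harari \cite{Har94} and to Harpaz and Wittenberg \cite{HW16}. Its difficulty is measured by the \emph{rank}, the total degree of the points with non-split fiber, and by the fields that split those fibers. Over an arbitrary number field one has the following results of Harpaz, Wei and Wittenberg and of Wei, Xu and Zhu.

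\begin{thm}[\cite{HWW22,WXZ}]
Let $X\to\mathbb P^1_k$ be a fibration into rationally connected varieties, with $X$ smooth and proper. Suppose that the rank is at most $2$, or that it is at most $4$ and quadratic extensions split all fibers. If $X_c(k)$ is dense in $X_c(\A_k)^{\Br}$ for all but finitely many $c\in\mathbb P^1(k)$, then $X(k)$ is dense in $X(\A_k)^{\Br}$.
\end{thm}

Over $\mathbb Q$, additive combinatorics also allows any number of non-split rational fibers \cite{Mat18,HW16}; see \cite{AW26} for a recent extension. All these results use the freedom to vary both the numerator and the denominator of the parameter.

In Question~\ref{question} the denominator is fixed, and much less is known. Colliot-Th\'el\`ene and Xu \cite{CTX13} and Colliot-Th\'el\`ene and Harari \cite{CTH16} treat families whose fibers are all split. One non-split fiber is allowed in \cite[Lemma~2.1]{WXZ}. Certain families with more non-split fibers have been treated under Schinzel's hypothesis \cite{Gun13}, which for two fibers is already of the strength of the twin prime conjecture.

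We treat two fibers unconditionally.

\begin{thm}\label{thm:fibration}
Let $X$ be a smooth geometrically integral variety over a number field $k$, and let $v_0$ be an archimedean place. Let $f:X\to\mathbb A^1_k$ have integral geometric generic fiber $X_{\bar\eta}$. Assume that:
\begin{enumerate}[label=\upshape(\roman*)]
\item the fibers above $0$ and $1$ have a component of multiplicity one, and the fibers above all other closed points are split;
\item $H^1_{\text{\'et}}(X_{\bar\eta},\mathbb Q/\mathbb Z)=0$ and $\Br(X_{\bar\eta})$ is finite;
\item for the rational points $c$ of a Hilbert subset, $X_c$ satisfies strong approximation with Brauer--Manin obstruction off $v_0$.
\end{enumerate}
Let $(x_v)\in X(\A_k)^{\Br}$, and suppose that $f$ is unbounded on the connected component of $x_{v_0}$ in $X(k_{v_0})$. Then $(x_v)_{v\ne v_0}$ lies in the closure of $X(k)$ in $X(\A_k^{v_0})$.
\end{thm}

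The condition at $v_0$ is automatic when $v_0$ is complex. Some such condition is necessary, because $k$ is discrete in $\A_k$.

The same method gives an integral counterpart of the theorem of Heath-Brown and Skorobogatov \cite{HBS02} for the following equation.

\begin{cor}\label{cor:norm}
Let $K/k$ be any finite extension and let $c\in k^*$. Let $v_0$ be an archimedean place. If $v_0$ is real and $K$ has no real place above it, assume that $c>0$ at $v_0$. Then the variety
\[N_{K/k}(x)=c\,t(t-1)\]
satisfies strong approximation with Brauer--Manin obstruction off $v_0$.
\end{cor}

Both statements reduce to strong approximation for one family of affine hypersurfaces, which occupies most of the paper.

\begin{thm}\label{thm:W}
Let $K_0,K_1$ be finite extensions of $k$, let $b_0,b_1,\nu\in k^*$, and let $W$ be the variety
\[b_0N_{K_0/k}(z_0)-b_1N_{K_1/k}(z_1)=\nu.\]
Let $v_0$ be an archimedean place such that $t=b_0N_{K_0/k}(z_0)$ is unbounded on $W(k_{v_0})$. Then $W$ satisfies strong approximation off $v_0$.

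More precisely, for every sufficiently large finite set of places $S$, any point of $\prod_{v\in S\setminus\{v_0\}}W(k_v)$ can be approximated by a point $(z_0,z_1)\in W(k)$ such that:
\begin{enumerate}[label=\upshape(\roman*)]
\item $z_i$ is integral outside $S$, and its prime factors outside $S$ have degree one over $k$;
\item $t$ is arbitrarily large at $v_0$ and, if $v_0$ is real, has any prescribed sign in which it is unbounded on $W(k_{v_0})$.
\end{enumerate}
\end{thm}

The analytic argument descends from the divisibility graphs of Tao \cite{Tao16} and of Helfgott and Radziwi\l\l{} \cite{HR21}. The closest earlier work is the recent study of shifted primes over $\mathbb Z$ by OpenAI \cite{OAI26}, by L\"u, Wang and Wu, and by Hughes \cite{Hug26}, who describes the work of the latter three authors. In particular, \cite[Theorem~3]{Hug26} correlates the primes with an arbitrary bounded multiplicative function. This is the kind of input needed when $k=\mathbb Q$ and one of the two fields is abelian.

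We take three ideas from these works: amplification by a small prime, a graph whose vertices carry long lists of prime divisors, and the use of a high moment. Hughes bounds his moment by a tensor product argument. We bound ours, in a similar spirit, by showing that the iterates of the graph depend very little on the residue class modulo a typical prime. None of their theorems is assumed. The major arcs are treated by the method of Matom\"aki and Radziwi\l\l{} \cite{MR16}, and the deduction of Theorem~\ref{thm:fibration} follows \cite{Har94} and \cite[\S9]{HW16}.

Our argument is bilinear. It leaves Question~\ref{question} open for three non-split fibers, and it does not settle the problem over $\mathbb P^1_k$ in higher rank.

\begin{terminology}
A variety is \emph{split} if it has a non-empty geometrically integral open subset. We write $\A_k^{v_0}$ for the adeles without the component at $v_0$. \emph{Strong approximation off $v_0$} means that $X(k)$ is dense in the image of $X(\A_k)$ in $X(\A_k^{v_0})$. For the version \emph{with Brauer--Manin obstruction}, replace $X(\A_k)$ by the set $X(\A_k)^{\Br}$ of points orthogonal to $\Br(X)$.

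Let $d=[k:\mathbb Q]$, let $\OO$ be the ring of integers, and let $k_\infty=k\otimes\mathbb R$. For archimedean $v$, let $|\cdot|_v$ be the usual absolute value, and put $|\cdot|=\max_v|\cdot|_v$. The absolute norm of an element or ideal is denoted by $\Nm$. Cubes are taken with respect to a fixed $\mathbb Z$-basis $e_1,\dots,e_d$ of $\OO$. We put $e(x)=e^{2\pi ix}$ and write $\E$ for an average.

We use \emph{Weyl's inequality} in the following form \cite[Proposition~4.3, Theorem~8.6]{GT12}. Let $g$ be a real polynomial of bounded degree in boundedly many variables. If $|\E_{x\in\{1,\dots,M\}^n}e(g(x))|\ge\eta$ with $0<\eta<1/2$, then there is an integer $1\le q\ll\eta^{-O(1)}$ such that every coefficient of $qg$ of degree $j\ge1$ is within $O(\eta^{-O(1)}M^{-j})$ of an integer.
\end{terminology}

\section{A correlation estimate over number fields}

Fix a nonzero $\nu\in\OO$, an integer $J\ge1$ and a real number $\beta\ge1$. For large $T$, put
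\[L=\log T,\qquad P=\exp((\log L)^2),\qquad H=P^{1/d},\qquad Q=L^\beta.\]
Let $\cP$ be a set of pairwise non-associate prime elements $p\in\OO$ with $|p/H-1|\le\delta$, where $\delta>0$ is fixed and small in terms of $J$ and $\nu$. Suppose that $\Pi=\#\cP\gg P/\log P$. Let $\tau\in k_\infty^*$ satisfy $\Nm\tau=T$ and $|\tau|_v\gg1$ for all $v$. Implied constants may depend on all fixed data, including $J$ and $\beta$.

\begin{prop}\label{prop:main}
Given $C_0,\alpha>0$, there are $\beta$ and $J$ with the following property. Let $g:\OO\to\mathbb C$ be supported where $|mH^J/\tau-1|\le1/4$. Suppose that:
\begin{enumerate}[label=\upshape(\alph*)]
\item $\sum|g|^2\ll TP^{-J}L^{C_0}$ and $\sum|g|^4\ll TP^{-J}L^{O(1)}$;
\item for some $c>0$, all integers $1\le q\le Q$, all $m_0\in\OO$, and all real linear forms $\xi$ on $k_\infty$ of norm at most $T^{10}$,
\[\sum_{m\equiv m_0\ (q)}g(m)\,e\bigl(\xi(\log(mH^J/\tau))\bigr)\ll T^{1-c}.\]
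\end{enumerate}
Put $F(n)=\sum_{p_1\cdots p_Jm=n}g(m)$, with $p_i\in\cP$. Then
\begin{equation}\label{eq:variance}
\sum_{h\in\OO}\Bigl|\sum_{y\in\cP}F(yh+\nu)\Bigr|^2\ll TPL^{-\alpha}.
\end{equation}
\end{prop}

We first split the sum in two. A quantity is \emph{negligible} if it is $O(TPL^{-A})$ for every $A$. A \emph{tuple} is $(y,p_1,\dots,p_J,m)$ with $y,p_i\in\cP$ and $m$ in the support of $g$. To a tuple, and to a pair of tuples, we attach
\[n=yp_1\cdots p_Jm,\qquad z=n-\nu y,\qquad s=z-z',\qquad t=n-n'=\nu(y-y')+s.\]
A nonzero element of norm $O(TP)$ has at most $L$ divisors in $\cP$. So each value of $z$ or of $n$ comes from at most $L^{J+1}$ tuples. For functions $b,b'$ on tuples and any $w\in\ell^1(\OO)$, this gives
\begin{equation}\label{eq:trivial}
\sum_{\text{pairs}}|b\,b'\,w(s)|\le L^{J+1}\|w\|_1\|b\|_2\|b'\|_2.
\end{equation}
Also $\sum_{\text{tuples}}|g(m)|^2\ll TPL^{C_0}$.

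Expand the square in \eqref{eq:variance}. The terms with $y=y'$ contribute $O(TL^{O(1)})$. Since distinct $y,y'$ are coprime, the other terms give the sum of $g(m)\overline{g(m')}$ over pairs with $s=0$ and $t\ne0$.

Identify $\mathrm{Hom}(\OO,\mathbb R/\mathbb Z)$ with $(\mathbb R/\mathbb Z)^d$, and write $\theta x$ for $n\mapsto\theta(xn)$. Let $\mathcal R$ be the set of points of order at most $Q$. Call $\theta$ \emph{major} if it is within $Q/H$ of $\mathcal R$, and \emph{minor} otherwise. Let $\mathcal J\subset\OO$ be a cube of side $Y=\lfloor H/Q^3\rfloor$, and put
\[w^\sharp(s)=\frac{\#\{(j,j')\in\mathcal J^2:j-j'=s\}}{Y^{2d}}\sum_{\rho\in\mathcal R}e(\rho(s)),\qquad w=\mathbf 1_{\{0\}}-w^\sharp.\]
The function $w$ is real and even, and $\|w\|_1\ll Q^{d+1}$. The points of $\mathcal R$ are $Q^{-2}$-separated. The usual bounds for the Fej\'er kernel therefore show that $\widehat w(\theta)=\sum w(s)e(\theta(s))$ is $O(1)$ everywhere and $O(Q^{-4})$ for major $\theta$.

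If $w(s)\ne0$, then $|\nu(y-y')+s|\le H/2$. Comparing norms, we find that
\begin{equation}\label{eq:coprime}
t=\nu(y-y')+s\ \text{ is either zero or prime to every element of }\cP.
\end{equation}
Likewise, distinct elements of $\cP$ are incongruent modulo every element of $\cP$.

Since $\|w^\sharp\|_\infty\ll L^{O(1)}/P$, the pairs with $t=0$ contribute negligibly when weighted by $w^\sharp$. Up to a negligible error, the sum \eqref{eq:variance} is thus $\cM^\sharp+\cM$, where
\[\cM^\sharp=\sum_{\text{pairs}}g(m)\overline{g(m')}\,w^\sharp(s),\qquad
\cM=\sum_{\text{pairs},\ t\ne0}g(m)\overline{g(m')}\,w(s).\]

\begin{lemma}\label{lem:major}
For all $\beta$ and $J$, the sum $\cM^\sharp$ is negligible.
\end{lemma}

\begin{proof}
Fix $\rho\in\mathcal R$, of order $q$. Its contribution is
\begin{equation}\label{eq:short}
\sum_{x\in\OO}\Bigl|Y^{-d}\sum_{\text{tuples},\ z\in x+\mathcal J}g(m)e(\rho(z))\Bigr|^2.
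\end{equation}
Let $\eta=L^{-C}$ with $C$ large. Divide the tuples into $L^{O(1)}$ classes by fixing $y,p_1,\dots,p_J$ modulo $q$ and placing $y$ within $O(\eta Y)$ of a point $y_0$. Let $\kappa$ be a fixed smooth compactly supported probability density on $k_\infty$, rescaled to have width $\eta Y/(H|\tau|_v)$ at each $v$. Its support has volume $R^{-1}$, where $R=TL^{O(1)}$.

Replace the point mass at $z$ by the law of $n\exp(\lambda)-\nu y_0$, where $\lambda$ has density $\kappa$, and replace $\mathcal J$ by the corresponding real cube. This moves mass by $O(\eta Y)$, so it only affects those $z$ within that distance of the boundary of $x+\mathcal J$. By Young's inequality, the square root of \eqref{eq:short} changes by $O(\eta(TPL^{C_0+J+1})^{1/2})$.

As $C$ is arbitrary, it suffices to show that the smoothed density coming from each class has negligible squared $L^2$ norm. Translate by $\nu y_0$, pass to logarithmic coordinates around $H\tau$, and apply Plancherel's theorem. The squared norm is
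\begin{equation}\label{eq:mellin}
\ll\frac1{TP}\int|\widehat\kappa(\xi)|^2\,|V_0(\xi)\cdots V_J(\xi)U(\xi)|^2\,d\xi.
\end{equation}
Here each $V_i$ is the sum of $e(\xi(\log(p/H)))$ over a subset of $\cP$. The factor $U$ is the sum of $g(m)e(\xi(\log(mH^J/\tau)))$ against a bounded function of period $q$. The range $|\xi|>T^{10}$ is negligible by the decay of $\widehat\kappa$.

Suppose that $n=n_0\exp(\lambda_n)$ runs over distinct elements of $\OO$ of norm at most $M$. Then
\begin{equation}\label{eq:mvt}
\int|\widehat\kappa(\xi)|^2\Bigl|\sum_nb_ne(\xi(\lambda_n))\Bigr|^2d\xi\ll(R+M)\sum_n|b_n|^2.
\end{equation}
Indeed, $\Nm(n-n')\ge1$ shows that a translate of the support of $\kappa$ contains $O(1+M/R)$ of the $\lambda_n$, and Plancherel's theorem gives \eqref{eq:mvt}.

Let $\vartheta=L^{-C'}$. On the set where $|V_1|\le\vartheta\Pi$, apply \eqref{eq:mvt} to $V_0V_2\cdots V_JU$. This set contributes $O(\vartheta^2TPL^{O(1)})$ to \eqref{eq:mellin}, with an exponent independent of $C'$.

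For the remaining set, let $j$ be least with $P^j\ge R$, and apply \eqref{eq:mvt} to $V_1^j$. We get
\[\int_{|V_1|>\vartheta\Pi}|\widehat\kappa|^2\ll(\vartheta\Pi)^{-2j}(2^dP)^j\,j!\,\Pi^j\le L^{O(j)}=T^{o(1)}.\]
By (b), this set contributes $O(T^{1-2c+o(1)})$. As $C'$ is arbitrary, the lemma follows.
\end{proof}

We now express $\cM$ in terms of a graph. Put
\[N=\lfloor L^{1/10}\rfloor,\quad u=\lceil\log L\rceil,\quad \ell=\lceil N\log P\rceil,\quad r=\lfloor L^{1/5}\rfloor,\quad\Delta=N\binom{N-1}{J}.\]
For $A\subset\cP$, let $[A]$ be the product of its elements. Consider pairs $(n,D)$ with $n\in\OO$, $D\subset\cP$ and $\#D=N$. An \emph{edge} from $(n,D)$ to $(n',D')$ consists of an element $s$ of the support of $w$ and decompositions
\[D=C\sqcup B,\quad D'=C\sqcup B',\qquad B=\{y\}\sqcup A,\quad B'=\{y'\}\sqcup A',\qquad \#A=\#A'=J,\]
such that
\[B\cap B'=\varnothing,\qquad t=\nu(y-y')+s\ne0,\qquad n-n'=[C]\,t.\]
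Its weight is $w(s)/\Delta$. No divisibility has been imposed yet, so the next lemma can be proved by Fourier analysis.

\begin{lemma}\label{lem:model}
There is $c_1>0$, depending only on $d$, such that for finitely supported functions $\Phi,\Phi'$ of $(n,D)$,
\[\sum_{\mathrm{edges}}\frac{w(s)}{\Delta}\,\frac{\Phi_{n,D}\overline{\Phi'_{n',D'}}}{\Nm[D\cup D']}\ll(LQ^{-c_1}+N^{-J/2})\|\Phi\|\|\Phi'\|,
\qquad\|\Phi\|^2=\sum_{n,D}\frac{|\Phi_{n,D}|^2}{\Nm[D]}.\]
\end{lemma}

\begin{proof}
Put $V=\sum_{p\in\cP}1/\Nm p\ll1$, and give $\cP$ the probability measure $\mu(p)=1/(V\Nm p)$.

We first claim that for each $\theta$, either $\theta x$ is major for every $x\in\cP$, or the kernel $e(\theta(\nu xy))$ has norm at most $\eta=LQ^{-2c_1}$ on $L^2(\mu)$. The measure $\mu$ is at most $L$ times the uniform measure on a cube of side $O(H)$. If the norm exceeds $\eta$, two applications of Cauchy--Schwarz give
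\[\E\,e\bigl(\theta(\nu(x-x')(y-y'))\bigr)\ge Q^{-8c_1}\]
on this cube. Weyl's inequality provides $q\ll Q^{O(c_1)}$ such that every $q\theta(\nu e_ie_j)$ is $O(Q^{O(c_1)}H^{-2})$ modulo $1$. Since $\nu$ divides $\Nm\nu$, we get $q\Nm\nu\cdot\theta x=O(Q^{O(c_1)}/H)$ for $x\in\cP$. The exponents depend only on $d$, so the claim follows for small $c_1$.

View $\Phi,\Phi'$ as symmetric functions on $\OO\times\cP^N$ that vanish on lists with a repetition. Passing to the measure $\mu^{\otimes N}$, and dividing the form and the squared norms by $V^N/N!$, turns the form into $V^{J+1}/J!$ times an average over $C,y,A,y',A'$. We may drop the conditions $t\ne0$ and $B\cap B'=\varnothing$: by Schur's test this changes the operator norm by $O(\|w\|_1/\Pi)$.

After Fourier transformation in $n$, the average at the frequency $\theta$ is
\[\E_C\,\widehat w(\theta[C])\,U(C)\overline{U'(C)},\qquad U(C)=\E_{y,A}\,\widehat\Phi(\theta;C,y,A)\,e(\theta(\nu[C]y)),\]
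with $U'$ defined in the same way. The $C$ for which $\theta[C]$ is major contribute $O(Q^{-4})$ to the operator norm.

Let $I\subset\{1,\dots,N\}$ have $J$ elements and let $i\notin I$. Regard the coordinates in $I$ as $A$, the $i$th as $y$, and the rest as $C$. Let $\pi_{I,i}$ be the orthogonal projection of $L^2(\mu^{\otimes N})$ onto the functions $h(C)e(-\theta(\nu[C]y))$ with $h$ supported where $\theta[C]$ is minor. The minor part of $\E_C|U(C)|^2$ is $\|\pi_{I,i}\widehat\Phi\|^2$. By symmetry this does not depend on $(I,i)$. It is therefore at most $\|\pi\|\|\widehat\Phi\|^2$, where $\pi$ is the average of all the $\pi_{I,i}$.

Suppose that some $j\in I$ lies outside $I'\cup\{i'\}$. Functions in the image of $\pi_{I,i}$ do not depend on the $j$th coordinate. Apply the claim to the coordinates $j$ and $i'$, with the others fixed. It gives $\|\pi_{I',i'}\pi_{I,i}\|\le\eta$. The remaining pairs of indices have proportion $O(N^{-J})$. Hence $\|\pi\|^2\ll\eta+N^{-J}$, which proves the lemma.
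\end{proof}

Let $\Omega=\prod_{p\in\cP}\OO/p$, with the uniform measure. Given $\omega\in\Omega$, say that $p$ \emph{divides} $n$ if $n\equiv\omega_p\pmod p$. Ordinary divisibility is the case $\omega=0$.

Call $D$ \emph{regular} if, for each $q\in\cP\setminus D$, no class modulo $q$ contains more than $J!\,2^J$ of the products $[A]$ with $A\subset D$ and $\#A=J$. The proportion of irregular $D$ is
\begin{equation}\label{eq:regular}
O(N^{3J}/\Pi).
\end{equation}
Indeed, by the Erd\H{o}s--Rado sunflower lemma, an irregular $D$ has three disjoint non-empty subsets of size at most $J$ whose products are congruent modulo some $q\notin D$. For given $q$ and given positions of these subsets, this has probability $O(\Pi^{-2})$, because the elements of $\cP$ are incongruent modulo $q$.

A pair $(n,D)$ is a \emph{vertex} for $\omega$ if $D$ is regular, every $p\in D$ divides $n$, and at most $u$ other elements of $\cP$ divide $n$. Let $G_\omega$ be the weighted adjacency operator on the vertices. It is bounded and self-adjoint.

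Consider a finitely supported family $\Phi=(\Phi_{n,D})$ of functions on $\Omega$. We assume that $\Phi_{n,D}$ does not depend on the coordinates in $D$, and that it vanishes unless $D$ is regular and $n$ has at most $u$ divisors outside $D$. For each $\omega$, such a family defines a function on the vertices. Let $\E_q$ and $\E_B$ denote averaging over the indicated coordinates, and put
\[\|\Phi\|^2=\sum_{n,D}\frac{\E|\Phi_{n,D}|^2}{\Nm[D]},\qquad
\mathcal I(\Phi)=\sum_{n,D}\sum_{q\in\cP}\frac{\E|(1-\E_q)\Phi_{n,D}|^2}{\Nm[D]}.\]
Thus $\|\Phi\|^2$ is the mean squared norm on the vertices, and $\mathcal I(\Phi)$ is the total influence of the coordinates. Put $\|\Phi\|_*^2=\|\Phi\|^2+\mathcal I(\Phi)$.

\begin{lemma}\label{lem:influence}
For any two such families,
\[\E\langle G_\omega\Phi,\Phi'\rangle\ll\bigl(LQ^{-c_1}+Q^{d+1}(u/N)^{J/2}\bigr)\|\Phi\|_*\|\Phi'\|_*.\]
\end{lemma}

\begin{proof}
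For a given edge, write $\Phi=\Phi_{n,D}$ and $\Phi'=\Phi'_{n',D'}$. Let $\E^*$ be the expectation conditional on $\omega_p=n$ for $p\in B$ and $\omega_p=n'$ for $p\in B'$. The left side is
\[\sum_{\text{edges}}\frac{w(s)}{\Delta\,\Nm[D\cup D']}\,\E^*\bigl[\Phi\overline{\Phi'}\bigr].\]
Decompose
\begin{equation}\label{eq:three}
\Phi\overline{\Phi'}=\E_{B'}\Phi\cdot\overline{\E_B\Phi'}+\E_{B'}\Phi\cdot\overline{(\Phi'-\E_B\Phi')}+(\Phi-\E_{B'}\Phi)\,\overline{\Phi'}.
\end{equation}
Applying $\E^*$ to the first term gives the unconditional mean $\E[\Phi\overline{\Phi'}]$. Its contribution is bounded by Lemma~\ref{lem:model}, applied for each $\omega$.

All terms of \eqref{eq:three} vanish off the event $\mathcal E$ that each of $n,n'$ has at most $u$ divisors outside $D\cup D'$. This event does not involve the coordinates in $D\cup D'$. Put
\[\mathcal S(\Psi)=\sum_{\text{edges}}\frac{|w(s)|}{\Delta\,\Nm[D\cup D']}\,\E^*\bigl[\mathbf 1_{\mathcal E}|\Psi|^2\bigr].\]
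By Cauchy--Schwarz and the symmetry between the two ends of an edge, it suffices to prove
\begin{equation}\label{eq:S}
\mathcal S(\E_{B'}\Phi)\ll\|w\|_1\|\Phi\|^2,\qquad
\mathcal S(\Phi-\E_{B'}\Phi)\ll\|w\|_1(u/N)^J\,\mathcal I(\Phi).
\end{equation}
The first bound follows from Jensen's inequality and $\sum1/\Nm p\ll1$, since there are $\Delta$ choices of $(y,A)$.

For the second, list $B'$ as $q_0=y',q_1,\dots,q_J$ and write
\[\Phi-\E_{B'}\Phi=\sum_{i=0}^J\Psi_i,\qquad\Psi_i=\E_{q_0}\cdots\E_{q_{i-1}}(1-\E_{q_i})\Phi.\]
Jensen's inequality gives
\[\frac{\E^*[\mathbf 1_{\mathcal E}|\Psi_i|^2]}{\Nm[B']}\le
\frac{\E\bigl[\mathbf 1_{\mathcal E}\,\mathbf 1_{q_i,\dots,q_J\text{ divide }n'}\,|(1-\E_{q_i})\Phi|^2\bigr]}{\Nm(q_0\cdots q_{i-1})}.\]
Fix $\omega,n,D,y,s$ and $q_0,\dots,q_i$. This fixes $t$, and $A$ then determines $n'$.

For given $A$, the indicators are nonzero for at most $(u+J+1)^J$ choices of $q_{i+1},\dots,q_J$, since they force $n'$ to have at most $u+J+1$ divisors outside $D$. The condition that $q_i$ divide $n'$ reads
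\[n-\frac{[D]\,t}{y\,[A]}\equiv\omega_{q_i}\pmod{q_i}.\]
By \eqref{eq:coprime}, it confines $[A]$ to at most one class modulo $q_i$. As $D$ is regular, it holds for $O(1)$ sets $A$.

Now sum over $y$, $s$ and $q_0,\dots,q_i$. We obtain $\mathcal S(\Psi_i)\ll\|w\|_1u^J(N/\Delta)\,\mathcal I(\Phi)$. Since $N/\Delta\ll N^{-J}$, this proves \eqref{eq:S}.
\end{proof}

A function on $\Omega$ has \emph{degree} at most $r$ if it is a sum of functions that each depend on at most $r$ coordinates. The next lemma is a form of Brun's sieve.

\begin{lemma}\label{lem:brun}
Let $n_1,\dots,n_j\in\OO$ with $j\le2\ell+1$. Let $\Psi:\Omega\to[0,1]$ depend only on which primes divide which $n_i$.
\begin{enumerate}[label=\upshape(\roman*)]
\item $\Psi$ is within $O(e^{-2r})$ in $L^2(\Omega)$ of a function of degree at most $r$.
\item If $\mathcal B\subset\OO$ is a unit times a cube with at least $T^{1/2}$ points, then $\E_{n\in\mathcal B}\Psi(-n)=\E\Psi+O(e^{-2r})$.
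\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the set of pairs $(p,\omega_p)$ for which $p$ divides some $n_i$, and let $h=\#\mathcal H$. M\"obius inversion gives $\Psi=\sum_{I\subset\mathcal H}c(I)$ with $|c(I)|\le2^{\#I}$. Let $\Psi_r$ be the part with $\#I\le r$. It equals $\Psi$ when $h\le r$. For $i\le r<h$ we have $\binom hi\le\binom h{r+1}\binom{r+1}i$. Hence
\[|\Psi-\Psi_r|\le3^{r+1}\binom h{r+1}.\]
Now $\E\binom hi\le\lambda^i/i!$ with $\lambda=\sum_pj/\Nm p\le r^{2/3}$, and $\binom h{r+1}^2\le\sum_{i>r}4^i\binom hi$. This proves (i).

Both $\Psi_r$ and $3^{r+1}\binom h{r+1}$ are combinations of indicators of residue classes. The norms of the moduli and the sum of the absolute values of the coefficients are $P^{O(r)}=T^{o(1)}$. Their means over $-\mathcal B$ therefore differ from their means over $\Omega$ by $O(T^{-1/(2d)+o(1)})$. This proves (ii).
\end{proof}

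\begin{proof}[Proof of Proposition~\ref{prop:main}]
Put $\varepsilon=L^{-\alpha-C_0}$. Choose first $\beta$ and then $J$ so that the factor in Lemma~\ref{lem:influence} is $o(\varepsilon/r)$. By Lemma~\ref{lem:major}, it remains to prove that $\cM\ll\varepsilon TPL^{C_0}$.

\emph{Step 1: the moment for random $\omega$.} Fix $D_0$. Let $\delta_0$ be the indicator of $(0,D_0)$ if this pair is a vertex, and zero otherwise. For $j\le\ell$, let $\Phi_j$ be the family whose $(n,D)$ entry is $(G_\omega^j\delta_0)(n,D)$, evaluated after setting $\omega_p=n$ for $p\in D$.

Each entry is a sum over walks of a weight times the indicator that all pairs on the walk are vertices. The walks of length at most $2\ell$ from $(0,D_0)$ have total absolute weight $P^{O(\ell)}=e^{o(r)}$. By Lemma~\ref{lem:brun}(i), $\Phi_j$ is within $e^{-2r+o(r)}$ of a family of degree at most $r$. The operator $\sum_q(1-\E_q)$ has norm at most $\Pi$. It preserves the functions of degree at most $r$, and has norm at most $r$ on them. Hence
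\[\mathcal I(\Phi_j)\le r\|\Phi_j\|^2+e^{-r}.\]
Lemma~\ref{lem:influence} now gives
\[\|\Phi_{j+1}\|^2=\E\langle G_\omega\Phi_j,\Phi_{j+1}\rangle\le\varepsilon\bigl(\|\Phi_j\|+e^{-r/2}\bigr)\bigl(\|\Phi_{j+1}\|+e^{-r/2}\bigr).\]
So $\|\Phi_{j+1}\|\le2\varepsilon\|\Phi_j\|+e^{-r/2}$. As $\ell\log L=o(r)$, we conclude that
\begin{equation}\label{eq:moment}
\E\|G_\omega^\ell\delta_0\|^2\ll(2\varepsilon)^{2\ell}.
\end{equation}

\emph{Step 2: ordinary divisibility.} Remove from the support of $g$ those $m$ with $|g(m)|>P$ and those with more than $u$ divisors in $\cP$. The latter number $O(TP^{-J}O(1)^u/u!)$. By (a) and \eqref{eq:trivial}, $\cM$ changes by a negligible amount.

Put $\widetilde g(n,D)=g(n/[D])$ if $[D]\mid n$ and $D$ is regular, and $\widetilde g(n,D)=0$ otherwise. This is a function on the vertices for $\omega=0$, and
\[\|\widetilde g\|^2\ll Z:=\binom\Pi NTP^{-J}L^{C_0}.\]
By Dirichlet's unit theorem, the $n$ that occur lie in a set $\mathcal B$ as in Lemma~\ref{lem:brun}(ii) with $\#\mathcal B\le TP^{O(N)}$.

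A walk of length $\ell$ moves $n$ by at most $\ell(2H)^N$, and each $n$ carries at most $2^{N+u}$ vertices. So at most $P^{O(N)}$ vertices can be reached from a given one in $\ell$ steps. Let $\delta_{n,D}$ be the indicator of a vertex $(n,D)$. Cauchy--Schwarz gives
\[\|G_0^\ell\widetilde g\|^2\le P^{O(N)}\sum_{\text{vertices }(n,D),\ n\in\mathcal B}\|G_0^\ell\delta_{n,D}\|^2.\]
Translation by $-n$ carries $G_0$ to $G_{-n}$ and $(n,D)$ to $(0,D)$. Expand the squared norms over closed walks, apply Lemma~\ref{lem:brun}(ii) to each walk, and use \eqref{eq:moment}. This yields $\|G_0^\ell\widetilde g\|^2\le P^{O(N)}(2\varepsilon)^{2\ell}Z$. Since $\ell\ge N\log P$, the spectral theorem and H\"older's inequality give
\begin{equation}\label{eq:lift}
|\langle G_0\widetilde g,\widetilde g\rangle|\le\|\widetilde g\|^{2-1/\ell}\|G_0^\ell\widetilde g\|^{1/\ell}\ll\varepsilon Z.
\end{equation}

\emph{Step 3: return to $\cM$.} The bound \eqref{eq:lift} remains true if irregular $D$ are admitted in $\widetilde g$ and in the graph. Indeed, the edges from one pair in the enlarged support to the others have total absolute weight at most $L^{J+1}\|w\|_1$, so this follows from Schur's test and \eqref{eq:regular}.

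Let $\cM'$ be the part of $\cM$ in which neither tuple repeats a prime among $y,p_1,\dots,p_J$. By \eqref{eq:trivial}, $\cM-\cM'$ is negligible. In $\cM'$ the two lists of primes are disjoint, by \eqref{eq:coprime}. Counting the choices of $C$, we see that the enlarged form equals
\[\frac1{J!^2\Delta}\binom{\Pi-2J-2}{N-J-1}\cM'.\]
Finally $\binom\Pi N\ll\Pi^{J+1}\Delta^{-1}\binom{\Pi-2J-2}{N-J-1}$ and $\Pi\ll P$. Therefore $\cM'\ll\varepsilon TPL^{C_0}$.
\end{proof}

\section{Strong approximation for the difference of two norms}

The following lemma will supply hypothesis (b) of Proposition~\ref{prop:main}. We normalize Lebesgue measure so that rings of integers have covolume one.

\begin{lemma}\label{lem:weyl}
Let $E$ be a number field of degree $n$. Let $\psi$ be a function on $E_\infty$ of bounded $C^1$ norm, supported where $|x-1|\le1/4$. Let $\zeta\in E_\infty^*$ with $T^{1/2}\le\Nm\zeta\ll T$. There is $c>0$, depending only on $E$, such that for all integers $1\le q\le T^c$, all $x_0\in\OO_E$ and all real linear forms $\xi$ of norm at most $T^{11}$,
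\[\sum_{x\equiv x_0\ (q)}\psi(x/\zeta)e\bigl(\xi(\log(x/\zeta))\bigr)=q^{-n}\int\psi(x/\zeta)e\bigl(\xi(\log(x/\zeta))\bigr)dx+O(T^{1-c}).\]
\end{lemma}

\begin{proof}
After multiplying by a unit, we may assume that all components of $\zeta$ have size $Z=(\Nm\zeta)^{1/n}$. If $|\xi|\le Z^{1/4}$, the summand has Lipschitz constant $O(Z^{-3/4})$, and we compare the sum with the integral directly.

Otherwise, integration by parts bounds the integral by $O(Z^{n-1/4})$. Cut the residue class into cubes $x_1+qh$, where $h$ runs over a cube of side $M=\lfloor Z^{9/10}\rflo\rfloor$. On each cube, $\psi$ is constant and the phase is a polynomial in $h$ of bounded degree, up to errors $O(qZ^{-1/10})$. The part of degree $j$ is
\[\pm\frac{q^j}j\sum_{\sigma:E\to\mathbb C}\xi_\sigma\Bigl(\frac{\sigma h}{\sigma x_1}\Bigr)^j,\qquad\max_\sigma|\xi_\sigma|\asymp|\xi|.\]
The embeddings $\sigma$ are linearly independent, so its largest coefficient has size $\asymp q^j|\xi|Z^{-j}$.

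Take the least $j\ge1$ with $|\xi|Z^{-j}\le Z^{-1/2}$. Then $|\xi|Z^{-j}$ exceeds $Z^{-3/4}$ if $j=1$, and $Z^{-3/2}$ if $j\ge2$. So the largest coefficient is $\gg M^{-j}Z^{3/20}$ and $\ll q^jZ^{-1/2}$. For small $c$, Weyl's inequality saves a power of $Z$ on every cube.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:W}]
The first assertion follows from the second. We write $N_i=N_{K_i/k}$ and $d_i=[K_i:k]$.

\emph{Step 1: local conditions.} Let $S$ contain the archimedean places, the places ramified in $K_0K_1$, those where one of $b_0,b_1,\nu$ is not a unit, and all primes of small norm. As $W$ is smooth, we may assume that the given local $z_{i,v}$ are invertible. After scaling the variables and the equation by $S$-units, we may assume that $b_i,\nu\in\OO$ and that the $z_{i,v}$ are integral at the finite places of $S$.

Choose an ideal $\mathfrak m$ that is highly divisible at these places and trivial elsewhere. Let $U_i$ be the group of units congruent to $1$ modulo $\mathfrak m$ in $\prod_{v\in S,\,v\nmid\infty}\OO_{K_i}\otimes\OO_v$. Let $\Lambda_i\subset\widehat\OO_{K_i}$ consist of the $x$ whose $S$-component lies in $(z_{i,v})U_i$ and which have no prime factor outside $S$ of degree greater than one over $k$. This set has positive Haar measure.

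Let $\lambda_i$ be the push-forward to $\widehat\OO$ of Haar measure on $\Lambda_i$ under $b_iN_i$. Up to a positive constant, it is a product of probability measures $\lambda_{i,S}\prod_{\mathfrak p\notin S}\lambda_{i,\mathfrak p}$. The first factor is uniform on an open coset of $N_i(U_i)$. The others are invariant under units and satisfy
\[\lambda_{i,\mathfrak p}(\mathfrak p^j)\le(j+1)^{d_i}\Nm\mathfrak p^{-j}.\]
Consequently, the Fourier coefficient of $\prod_{\mathfrak p\notin S}\lambda_{i,\mathfrak p}$ at a character of conductor $\mathfrak q$ depends only on $\mathfrak q$. It is a real multiplicative function $\gamma_i(\mathfrak q)$, and
\begin{equation}\label{eq:gamma}
|\gamma_i(\mathfrak q)|\le\mathrm d(\mathfrak q)^{O(1)}/\Nm\mathfrak q,
\end{equation}
where $\mathrm d$ is the divisor function. Since $S$ contains the small primes, we have $\lambda_{i,\mathfrak p}(\mathfrak p)\le1/2$ and $|\gamma_i(\mathfrak p)|\le1/2$.

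Choose $(\zeta_0,\zeta_1)\in W(k_\infty)$ equal to the given point away from $v_0$, with $t$ very large, and of the required sign, at $v_0$. Put $\tau=b_0N_0(\zeta_0)$ and $T=\Nm\tau$. Then $|\tau|_v\asymp|\tau-\nu|_v\gg1$ for all archimedean $v$.

Fix smooth functions $\psi_i\ge0$, with very small support around $1$ and with $\psi_i(1)>0$. Summing over $x\in\OO_{K_i}\cap\Lambda_i$, put
\[g_0(m)=\sum_{b_0N_0(x)=m}\psi_0(xH^{J/d_0}/\zeta_0),\qquad g_1(h)=\sum_{b_1N_1(x)=h}\psi_1(xH^{1/d_1}/\zeta_1).\]
Both functions are $O(\mathrm d^{O(1)})$. So there is $C_0\ge1$, depending only on the fields, with
\[\sum g_0^2\ll TP^{-J}L^{C_0},\qquad\sum g_0^4\ll TP^{-J}L^{C_0},\qquad\sum g_1^2\ll TP^{-1}L^{C_0}.\]
Take $\beta$ and $J$ from Proposition~\ref{prop:main}, with $\alpha=C_0+2$.

\emph{Step 2: the primes.} Let $E$ be a number field containing $K_0$ and $K_1$. Consider the prime elements $\varpi\equiv1\pmod{\mathfrak m}$ of $E$, of absolute degree one, for which $\varpi H^{-1/[E:k]}$ lies in a small fixed neighborhood of $1$. By Hecke's equidistribution theorem \cite{Hec20}, there are $\gg P/\log P$ of them. Their norms to $k$ are prime, and each ideal occurs $O(1)$ times. Keeping one norm for each ideal gives a set $\cP$ as in Section~2.

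Each $p\in\cP$ is the norm of the element $N_{E/K_i}(\varpi)$. This is a prime of degree one, lies in $U_i$, and is close to $H^{1/d_i}$ in ratio. So it suffices to prove that for large $T$,
\[\Sigma(g_0):=\sum_{y,p_1,\dots,p_J\in\cP}\ \ \sum_{p_1\cdots p_Jm-yh=\nu}g_0(m)g_1(h)>0.\]
Indeed, take the two elements $x$ in a nonzero term, and multiply them by the chosen elements above $p_1,\dots,p_J$ and above $y$ respectively. The resulting point of $W$ has all the required properties.

\emph{Step 3: a model for $g_0$.} Let $\Psi$ be the fixed smooth function such that $\Psi(mH^J/\tau)\,dm$ is the push-forward of $\psi_0(xH^{J/d_0}/\zeta_0)\,dx$ under $b_0N_0$. It is non-negative, and $\Psi(1)>0$.

Let $\varphi$ be bounded and of period $T^{o(1)}$, and let $\chi(m)=e(\xi(\log(mH^J/\tau)))$ with $|\xi|\le T^{10}$. We claim that, for some $c>0$,
\begin{equation}\label{eq:count}
\sum_mg_0(m)\varphi(m)\chi(m)=\int\varphi\,d\lambda_0\int\Psi(mH^J/\tau)\chi(m)\,dm+O(T^{1-c}).
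\end{equation}
To see this, detect the condition on the prime factors of $x$ by $\sum_{\mathfrak d\mid x}\mu(\mathfrak d)$, where $\mathfrak d$ is composed of the forbidden primes. These ideals have squarefull norm. So the terms with $\Nm\mathfrak d>T^{c'}$ contribute $O(T^{1-c'/3})$ to either side. For small $c'$, Lemma~\ref{lem:weyl} applies to the other terms. The same argument evaluates $\sum g_1(h)\varphi(h)$ against a weight of bounded $C^1$ norm in the variable $hH/(\tau-\nu)$.

Put
\[g^\sharp(m)=\Psi(mH^J/\tau)\sum_\rho\widehat\lambda_0(\rho)e(\rho(m)),\qquad\widehat\lambda_0(\rho)=\int e(-\rho)\,d\lambda_0.\]
Here $\rho$ runs over the characters of $\widehat\OO$ whose conductor has prime-to-$S$ part of norm at most $Q^d$. There are $L^{O(1)}$ nonzero terms, and every character of order at most $Q$ is included.

Apply Lemma~\ref{lem:weyl} over $k$ to each term. It shows that $g^\sharp$ also satisfies \eqref{eq:count} when $\varphi$ has period at most $Q$. Together with \eqref{eq:gamma}, it also gives
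\[\sum|g^\sharp|^2\ll TP^{-J}\sum_\rho|\widehat\lambda_0(\rho)|^2\ll TP^{-J}L.\]
Moreover $g^\sharp\ll L^{O(1)}$. Thus $g=g_0-g^\sharp$ satisfies (a) and (b). Cauchy--Schwarz in $h$ and Proposition~\ref{prop:main} give
\begin{equation}\label{eq:error}
\Sigma(g_0)-\Sigma(g^\sharp)\ll(TP^{-1}L^{C_0})^{1/2}(TPL^{-\alpha})^{1/2}=T/L.
\end{equation}

\emph{Step 4: the main term.} Fix $y$ and $a=p_1\cdots p_J$. We apply the analogue of \eqref{eq:count} for $g_1$. Up to $O(T^{1-c}L^{O(1)})$, the contribution to $\Sigma(g^\sharp)$ is an archimedean integral multiplied by
\[\int\mathbf 1_{a\mid yh+\nu}\sum_\rho\widehat\lambda_0(\rho)\,e\Bigl(\rho\Bigl(\frac{yh+\nu}a\Bigr)\Bigr)d\lambda_1(h).\]
The archimedean integral is $\gg T/P$ when $\delta$ is small, because $(yh+\nu)H^J/(a\tau)$ is close to $1$ whenever $hH/(\tau-\nu)$ is.

If $y\mid a$, the displayed integral is zero. Otherwise, since $ay$ is prime to the conductors, it is a positive constant times three factors.
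\begin{itemize}
\item The primes dividing $a$ contribute at least $2^{-J}/\Nm a$.
\item The places in $S$ contribute the integral against $\lambda_{1,S}$ of the density of $\lambda_{0,S}$ at $(yh+\nu)/a$. This does not depend on $a$ and $y$, which lie in both groups $N_i(U_i)$. It is positive because of the given local points.
\item The remaining primes contribute Ramanujan sums evaluated at the unit $\nu/a$. Their total is
\[\sum_{\Nm\mathfrak q\le Q^d}\mu(\mathfrak q)\gamma_0(\mathfrak q)\gamma_1(\mathfrak q)=\prod_{\mathfrak p\notin S}\bigl(1-\gamma_0(\mathfrak p)\gamma_1(\mathfrak p)\bigr)+o(1)\gg1.\]
\end{itemize}
Summing over the primes, we get
\[\Sigma(g^\sharp)\gg T(\Pi/P)^{J+1}\gg T(\log L)^{-2J-2}.\]
By \eqref{eq:error}, $\Sigma(g_0)>0$ for large $T$.
\end{proof}

\section{Proof of Main Theorem}

We use Harari's formal lemma in the following form (\cite[\S2.6]{Har94}, \cite[Th\'eor\`eme~1.4]{CT03}). Let $X^0$ be a dense open subset of a smooth geometrically integral variety $X$, and let $B\subset\Br(X^0)$ be a finite subgroup. Then $X^0(\A_k)^B$ is dense in $X(\A_k)^{B\cap\Br(X)}$.

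We also use a consequence of class field theory. If $K/k$ is finite, an idele on which all characters of the maximal abelian subextension vanish lies in $k^*N_{K/k}(\A_K^*)$.

\begin{proof}[Proof of Theorem~\ref{thm:fibration}]
\emph{Step 1: Brauer classes.} By (ii), some finite subgroup $B\subset\Br(X_\eta)$ generates $\Br(X_\eta)$ modulo $\Br(k(t))$. Choose a finite set $M\ni0,1$ of closed points such that, over $U=\mathbb A^1_k\setminus M$, the map $f$ is smooth with geometrically integral fibers and $B\subset\Br(X_U)$.

By (ii) and the specialization theorem \cite[Proposition~4.1]{HW16}, $B$ surjects onto $\Br(X_c)/\Br(k)$ for all $c$ in a Hilbert subset $\mathcal H\subset U$. We may assume that (iii) holds on $\mathcal H$. It is enough to find $c\in\mathcal H(k)$ and a point of $X_c(\A_k)^B$ that approximates $(x_v)$ off $v_0$.

For $m\in M$, let $a_m\in k(m)$ be its coordinate. Choose a component of $X_m$ of multiplicity one, geometrically integral if $m\ne0,1$. Let $Y_m$ be a dense open subset of it that meets no other component and along which $f$ is smooth. After shrinking $Y_m$, the residues $\partial_m(b)$ for $b\in B$ define a connected abelian \'etale cover of $Y_m$, with group $G_m$.

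Let $k_m\subset k'_m$ be the fields of constants of $Y_m$ and of this cover. Let $H_m$ be the kernel of $G_m\to\Gal(k'_m/k_m)$, and let $K_m$ be the Galois closure of $k'_m/k(m)$. For $m\ne0,1$ we have $k_m=k(m)$ and $K_m=k'_m$. Let $B^+\subset\Br(X_U)$ be generated by $B$ and the classes
\[\mathrm{Cores}_{k(m)/k}(t-a_m,\chi),\qquad m\in M,\quad\chi\in\mathrm{Hom}(\Gal(K_m/k(m)),\mathbb Q/\mathbb Z).\]

The component of $x_{v_0}$ contains a connected component $\mathcal C$ of $X_U(k_{v_0})$ on which $f$ is unbounded. Move $x_{v_0}$ into $\mathcal C$; this does not affect the pairing with $\Br(X)$. By the formal lemma, we may assume that $(x_v)\in X_U(\A_k)^{B^+}$.

Put $t_v=f(x_v)$. For $i=0,1$, class field theory gives $b_i\in k^*$ and an idele $(z_{i,v})$ of $K_i$ with
\[t_v-i=b_iN_{K_i/k}(z_{i,v})\quad\text{for all }v.\]
This is an adelic point of the variety $W$ with $\nu=1$. Since $\mathcal C$ is connected, every element of $f(\mathcal C)$ lifts to $W(k_{v_0})$.

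\emph{Step 2: choice of the fiber.} Choose a large finite set $S$ and a model $\mathcal X\to\mathbb A^1_{\OO_S}$, so that the given neighborhood of $(x_v)$ only requires integrality outside $S$. We may assume that outside $S$:
\begin{itemize}
\item the $x_v$ are integral on $\mathcal X_U$, and $B^+$ extends to $\mathcal X_U$;
\item the closures of the points of $M$ are disjoint and \'etale, and the $K_m$ are unramified;
\item the $Y_m$ and their covers extend to models $\mathcal Y_m$ with the same properties.
\end{itemize}
By the Lang--Weil estimate, we may also assume that the closed fibers of $\mathcal X_U$ over the model of $U$, and those of $\mathcal Y_m$ over the places of $k_m$, have rational points. By the geometric Chebotarev theorem \cite[Lemma~1.2]{Eke90}, we may assume that at a place split in $k'_m$, every element of $H_m$ is the Frobenius of such a point. Note that
\begin{equation}\label{eq:Ssum}
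\sum_{v\in S}\inv_vb(x_v)=0\qquad(b\in B^+).
\end{equation}

Choose distinct places $v_m\notin S$, with $v_m$ completely split in $K_m$. Choose $t'_{v_m}\in\OO_{v_m}$ such that $t'_{v_m}-a_m$ has valuation one at some place of $k(m)$. Membership in $\mathcal H$ can be forced by congruence conditions at finitely many further places, in classes where $t(t-1)$ is a unit \cite{Eke90}. At all these new places, the prescribed values of $t$ lift to $W$.

Apply Theorem~\ref{thm:W} to the enlarged set of places. We obtain $c\in\OO_S\cap\mathcal H(k)$ that lies in $f(\mathcal C)$ at $v_0$, is close to $t_v$ for $v\in S\setminus\{v_0\}$, and is close to each $t'_{v_m}$. Since $K_0$ and $K_1$ are Galois over $k$, every place outside $S$ dividing $c-i$ splits completely in $K_i$, for $i=0,1$.

\emph{Step 3: local points.} For $v\in S\setminus\{v_0\}$, the implicit function theorem gives $x'_v\in X_c(k_v)$ close to $x_v$. Choose $x'_{v_0}\in X_c(k_{v_0})\cap\mathcal C$. Then \eqref{eq:Ssum} holds for the $x'_v$.

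Let $v\notin S$. If $c$ meets no point of $M$ modulo $v$, Hensel's lemma gives $x'_v\in\mathcal X_c(\OO_v)$, and $B$ vanishes at it. Otherwise there are a unique $m$ and a unique place $w\mid v$ of $k(m)$ with $n_v=w(c-a_m)>0$, and $w$ has degree one over $v$. Let $\Sigma_m$ be the set of these $v$.

There is a place of $k_m$ of degree one above $w$. This is clear for $m\ne0,1$, and follows from Step~2 for $m=0,1$. Choose a rational point $\xi_v$ of the corresponding fiber of $\mathcal Y_m$, and lift it to $x'_v\in\mathcal X_c(\OO_v)$. With the appropriate sign convention for residues, \cite[Corollaire~2.4.3]{Har94} gives
\[\inv_vb(x'_v)=n_v\,\partial_m(b)(\Fr_{\xi_v})\qquad(b\in B).\]
Hence
\[\sum_v\inv_vb(x'_v)=\sum_{m\in M}\partial_m(b)(\sigma_m),\qquad\sigma_m=\sum_{v\in\Sigma_m}n_v\Fr_{\xi_v}\in G_m.\]

We claim that $\sigma_m\in H_m$. For $m=0,1$, this holds term by term, by complete splitting. For other $m$, let $\chi$ be a character of $\Gal(K_m/k(m))$. Then $\chi(\sigma_m)$ is, up to sign, the sum of the invariants of $(c-a_m,\chi)$ outside $S$. This sum vanishes by \eqref{eq:Ssum} and global reciprocity.

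Finally, $v_m\in\Sigma_m$, $n_{v_m}=1$ and $\Fr_{\xi_{v_m}}\in H_m$. Replace $\xi_{v_m}$ by a point with Frobenius $\Fr_{\xi_{v_m}}-\sigma_m$. Then every $\sigma_m$ is zero, and $(x'_v)\in X_c(\A_k)^B$ is the required point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:norm}]
The variety $X$ in question is smooth. Apply the formal lemma on $t(t-1)\ne0$ to the classes $(t,\chi)$, where $\chi$ runs over the characters of the maximal abelian subextension of $K/k$. It then suffices to approximate adelic points $(t_v,x_v)$ of this open set for which $t_v=bN_{K/k}(z_v)$, with $b\in k^*$ and $(z_v)$ an idele of $K$.

Such a point is the image of the adelic point $(z_v,x_v/z_v)$ of
\[W:\quad bN_{K/k}(z_0)-(bc)^{-1}N_{K/k}(z_1)=1\]
under the morphism $W\to X$ given by $t=bN_{K/k}(z_0)$ and $x=z_0z_1$. By hypothesis, either the norm is surjective at $v_0$, or $b$ and $(bc)^{-1}$ have the same sign there. So $t$ is unbounded on $W(k_{v_0})$, and Theorem~\ref{thm:W} applies.
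\end{proof}

\end{document}
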